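\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\T{\mathbf{T}}
\def\A{\mathbf{A}}
\def\OL{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\fa{\mathfrak{a}}
\def\eps{\epsilon}
\def\rhobar{\overline{\rho}}
\def\chibar{\overline{\chi}}
\def\Qpbar{\overline{\Q}_p}
\def\Ybar{\overline{Y}}
\def\Ft{\widetilde{F}}
\def\At{\widetilde{A}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Frob{\mathrm{Frob}}
\def\ad{\mathrm{ad}}
\def\sw{\mathrm{sw}}
\def\Nm{\mathrm{N}}
\def\Sym{\mathrm{Sym}}
\def\Rmk{R^{\mathrm{mk}}}
\def\Rloc{R^{\mathrm{loc}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
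\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Integral modularity lifting in parallel weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hecke algebra of Katz Hilbert modular forms of parallel weight one, torsion included, is a Galois deformation ring. The totally real field~$F$ and the prime~$p$ are arbitrary, with~$p=2$ allowed, and so is the ramification away from~$p$. The residual representation is assumed to be ordinarily modular and absolutely irreducible over~$F(\zeta_{p^\infty})$. When~$p$ is unramified in~$F$, this covers every non-Eisenstein mod~$p$ eigensystem of weight one.
\end{abstract}

\maketitle

\section{Introduction}

Let~$F$ be a totally real field of degree~$d$ and let~$p$ be a prime. Consider a totally odd two-dimensional representation of~$G_F$, unramified above~$p$, over a finite ring of $p$-power order. It should come from a Katz modular form of parallel weight one, even when neither object lifts to characteristic zero. For~$F=\Q$, $p>2$ and irreducible reduction, Calegari and Geraghty~\cite{CG} proved this at minimal level. Calegari~\cite[Theorem~1.2]{Cal} extended their result to non-minimal level, for deformations which have Teichm\"uller determinant and an unramified quotient at every ramified prime. For general~$F$, Deo, Dimitrov and Wiese~\cite{DDW} constructed the expected surjection~$R\to\T$. The aim of this paper is to prove that it is an isomorphism. In comparison with~\cite{Cal}, we remove the restrictions on the field, on the prime, on the determinant, and on the ramification away from~$p$.

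Let~$E/\Q_p$ be a sufficiently large finite extension, with integers~$\OL$, uniformizer~$\varpi$ and residue field~$k$. We call a representation \emph{totally odd} if every complex conjugation has trace~$0$ and determinant~$-1$. Throughout the paper,
$$\rhobar:G_F\to\GL_2(k)$$
is a continuous representation which is unramified at all places above~$p$, has its eigenvalues in~$k$, and satisfies the following hypotheses.
\begin{enumerate}
\item[(H1)] It is \emph{ordinarily modular}: it arises from a cuspidal Hilbert eigenform of parallel weight at least two which is nearly ordinary at all places above~$p$.
\item[(H2)] Its restriction to~$G_{F(\zeta_{p^\infty})}$ is absolutely irreducible.
\end{enumerate}
If some place above~$p$ is unramified over~$\Q$, then its inertia group surjects onto $\mathrm{Gal}(F(\zeta_{p^\infty})/F)$, so~(H2) says only that~$\rhobar$ is absolutely irreducible. Hypothesis~(H1) holds whenever~$\rhobar$ comes from a Katz eigenform of weight one~\cite{DW,DDW}, so it is necessary for the theorems below. If~$F=\Q$, both hypotheses hold for every odd absolutely irreducible~$\rhobar$ unramified at~$p$, by~\cite{KW} and~\cite[Theorem~2.6]{Edi}.

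\begin{theorem}\label{theorem:example}
Let~$A$ be an Artinian local $\OL$-algebra with residue field~$k$. Let $\rho:G_F\to\GL_2(A)$ be a continuous totally odd lift of~$\rhobar$ which is unramified above~$p$. Then there is a normalized cuspidal Katz eigenform over~$A$, of parallel weight one and level prime to~$p$, whose $T_w$-eigenvalue is $\tr\rho(\Frob_w)$ at every place~$w$ where~$\rho$ is unramified.
\end{theorem}

To state the $R=\T$ theorem behind this, we need a version of the modified deformation problems of~\cite{Cal}. Write~$G_w\supset I_w$ for the decomposition and inertia groups at~$w$, and~$\Frob_w$ for an arithmetic Frobenius. A \emph{marking} of $\rho:G_w\to\GL_2(A)$ is an unramified character $\chi:G_w\to A^\times$ such that, with $\chi'=\chi^{-1}\det\rho$,
\begin{equation}\label{eq:mark}
\tr\rho(g)=\chi(g)+\chi'(g),\qquad (\rho(g)-\chi'(g))(\rho(h)-\chi(h))=0\qquad(g,h\in G_w).
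\end{equation}
Over a field, this says that~$\chi$ is a quotient of~$\rho$. Identities of this kind are used in~\cite{Sno,Cal,CS}.

Let~$S$ and~$P$ be disjoint finite sets of finite places prime to~$p$, such that~$\rhobar$ is unramified outside~$S\cup P$. For each~$w\in P$, suppose given a marking~$\chibar_w$ of~$\rhobar|G_w$. Let~$R$ be the complete local $\OL$-algebra which classifies
\begin{enumerate}
\item a totally odd deformation~$\rho$ of~$\rhobar$, unramified outside~$S\cup P$, together with
\item a marking~$\chi_w$ of~$\rho|G_w$ lifting~$\chibar_w$, for each~$w\in P$.
\end{enumerate}
Nothing is imposed at~$S$, and one may always take~$P=\emptyset$. The ring~$R$ is topologically generated by the traces of~$\rho$ and the elements~$\chi_w(\Frob_w)$.

Let~$\sw_w$ be the Swan conductor of~$\rhobar$ at~$w$, and put
$$\n=\prod_{w\in P}w^{\sw_w+1}\prod_{w\in S}w^{\sw_w+2}.$$
Let~$S_1(\n,E/\OL)$ be the module of Katz cusp forms of parallel weight one and level~$U_1(\n)$. Let~$\T$ be the $\OL$-algebra of its endomorphisms generated by the diamond operators and by~$T_w$ for all~$w$; we write~$U_w$ for~$T_w$ when~$w\mid\n$. Let~$\m\subset\T$ be the ideal generated by~$\varpi$ and by lifts of
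$$T_w-\tr\rhobar(\Frob_w),\ \ \langle w\rangle-\det\rhobar(\Frob_w)\ \ (w\nmid\n),\qquad U_w-\chibar_w(\Frob_w)\ \ (w\in P),\qquad U_w\ \ (w\in S).$$

\begin{theorem}\label{theorem:main}
The ideal~$\m$ is maximal, and there is an isomorphism $R\simeq\T_\m$ which sends $\tr\rho(\Frob_w)$ to~$T_w$ for~$w\nmid\n$ and $\chi_w(\Frob_w)$ to~$U_w$ for~$w\in P$. The Pontryagin dual of~$S_1(\n,E/\OL)_\m$ is free of rank one over~$R$, generated by the first Fourier coefficient.
\end{theorem}

To recover~\cite[Theorem~1.2]{Cal}, take~$F=\Q$, $p>2$ and~$S=\emptyset$, and pass to coinvariants under the diamond operators of $p$-power order (see Remark~\ref{remark:compare}).

\subsection{Theorem~\ref{theorem:main} implies Theorem~\ref{theorem:example}}
Take~$P=\emptyset$, and let~$S$ be the set of places where~$\rho$ ramifies. The last assertion of Theorem~\ref{theorem:main} identifies $S_1(\n,A)_\m$ with $\Hom_\OL(\T_\m,A)$. The ring homomorphism $\T_\m\simeq R\to A$ defined by~$\rho$ corresponds to the required eigenform.

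\subsection{The method, and earlier work}
Over totally real fields, the argument of Buzzard and Taylor~\cite{BT} has been extended to representations in characteristic zero (see~\cite{PS}), and there are companion form theorems for $p$-distinguished representations over finite fields~\cite{GK,Kas}. These results do not determine~$R$. Emerton, Reduzzi and Xiao~\cite{ERX} adapted the patching of complexes from~\cite{CG}. That approach needs control at~$p$ of the Galois representations in higher coherent cohomology, and their results are partly conjectural when~$d>2$.

Following Wiese~\cite{Wie} and Calegari~\cite{Cal}, we begin in higher weight and descend to weight one using $q$-expansions. In~\cite{Cal} the descent is made modulo~$\varpi$, and is followed by patching in weight one. We descend directly over any Artinian quotient of~$R$, so that higher coherent cohomology never appears. There are three steps.

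First, we show that an ordinary deformation ring~$R_\kappa$ in weight~$\kappa\geq3$ is finite over~$\OL$ and that its points are modular. This is well known if~$\rhobar$ has large image. We need it under~(H2) alone, which allows cases excluded from Allen's $2$-adic dihedral theorem~\cite{All}, such as representations induced from~$\Q(\sqrt{-23})$. We therefore give a proof, using auxiliary primes at which Frobenius is residually non-scalar but perhaps not semisimple. For other approaches to small residual image, see~\cite{KT,Tho,DT}.

Second, we show that~$R_\kappa$ is flat over~$\OL$ and carries a universal eigenform. As in~\cite{Boc,KW,Sno}, flatness comes from finiteness and the depth of the local rings. The generic fibre is controlled by a theorem of Newton and Thorne~\cite{NT}.

Third, we prove a classicality theorem with torsion coefficients: a weight one form on the ordinary locus which is an eigenvector for every~$T_v$, $v\mid p$, has no poles (Theorem~\ref{theorem:classical}). This uses Diamond's description~\cite{D2} of~$T_v$, and allows~$p$ to ramify in~$F$.

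\begin{remark}
We do not treat Eisenstein maximal ideals or partial weight one. We have also not been able to remove~(H2). An absolutely irreducible~$\rhobar$ violates it only if it is induced from a quadratic subextension of~$F(\zeta_{p^\infty})/F$ which is unramified at all finite places.
\end{remark}

\section{Preliminaries}

The formation of~$R$ and~$\T_\m$ commutes with enlarging~$E$, which we do freely. We write~$\eps$ for the cyclotomic character. We often use Carayol's theorem~\cite{Car}: a deformation of an absolutely irreducible representation is determined by its trace, and is defined over the ring generated by the traces.

\subsection{Local rings with a marking}
Put $N(g)=\rho(g)-\chi(g)$. Given the first identity in~\eqref{eq:mark}, the matrix $\chi'(g)-\rho(g)$ is the adjugate of~$N(g)$. The second identity then says that any two columns of the matrices~$N(g)$, $g\in G_w$, have determinant zero. Two special cases will be used.
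\begin{itemize}
\item If~$A$ is local and some entry of some~$N(g)$ is a unit, then~$\chi$ is a marking if and only if~$\rho$ has a free quotient of rank one with character~$\chi$.
\item If~$\rho$ is unramified, then~$\chi$ is a marking if and only if~$\chi(\Frob_w)$ is a root of the characteristic polynomial of~$\rho(\Frob_w)$.
\end{itemize}

Let~$w$ be a finite place. Put $n=[F_w:\Q_p]$ if~$w\mid p$, and~$n=0$ otherwise. Let~$\Lambda$ be a complete Noetherian local $\OL$-algebra with residue field~$k$, and let $\psi:G_w\to\Lambda^\times$ lift~$\det\rhobar$. Let~$\Rmk_w$ be the $\Lambda$-algebra classifying lifts of~$\rhobar|G_w$ with determinant~$\psi$, together with a marking which lifts a given marking~$\chibar$. The next lemma is a variant of a theorem of Snowden~\cite{Sno}.

\begin{lemma}\label{lemma:CM}
The ring~$\Rmk_w$ is flat over~$\Lambda$, and $\Rmk_w\otimes_\Lambda k$ is Cohen--Macaulay of dimension~$n+3$.
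\end{lemma}

\begin{proof}
Let~$\chi$ be the universal unramified lift of~$\chibar$, defined over $B=\Lambda[[X]]$, and let $\eta=\psi\chi^{-2}$. To give a lift~$\rho=\chi+N$ marked by~$\chi$ is to give a matrix-valued function~$N$, with the right reduction, such that $\tr N=\chi'-\chi$, any two columns have determinant zero, and
$$N(gh)=\chi'(g)N(h)+\chi(h)N(g).$$
Indeed, the first two conditions give $\det\rho=\psi$ and $N(g)N(h)=(\chi'-\chi)(g)N(h)$, and the third is then equivalent to the multiplicativity of~$\rho$. It says that the entries of~$N/\chi$ are cocycles for~$\eta$.

The complex $R\Gamma(G_w,B(\eta))$ is perfect and compatible with base change. Its reduction to~$k$ has cohomology in degrees $0,1,2$, Euler characteristic~$-n$, and $h^2\leq1$. Hence the complex of cochains of positive degree is represented by a map $c=(c_1,\dots,c_m):B^m\to B$, where $m=n+2$. So $Z^1(G_w,M(\eta))=\ker(c\otimes M)$ for finite $B$-modules~$M$. Moreover~$c$ is non-zero modulo~$\m_\Lambda$, because $H^2(G_w,k[[X]](\eta))$ is torsion by local duality.

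Let $(b_i)\in\ker c$ correspond to the coboundary~$\eta-1$. Then~$N$ corresponds to matrices $N_1,\dots,N_m$ with $\tr N_i=b_i$ and $\sum c_iN_i=0$. The~$N_i$ span the same $B$-module as the~$N(g)$, since the module representing~$Z^1$ is generated by the values of the universal cocycle.

Let~$\mathcal P$ be the polynomial ring over~$B$, in~$3m$ variables, of matrices~$N_i$ with trace~$b_i$. Let~$I$ be the ideal of $2\times2$ minors of $(N_1|\cdots|N_m):\mathcal P^{2m}\to\mathcal P^2$, and let~$\mathcal C$ be the cokernel of this map. The matrix $N_0=\sum c_iN_i$ has trace zero, so there is a well-defined map
$$\mu:\Sym^2\mathcal C\to\mathcal P/I,\qquad xy\mapsto\det(x,N_0y).$$
Its image is generated by the entries of~$N_0$. Thus~$\Rmk_w$ is the completion of the cokernel of~$\mu$ at a $k$-point.

Suppose first that~$\Lambda=k$. By choosing a line which contains all the columns, we see that each fibre of $\Spec\mathcal P/I\to\Spec B$ is the image of an affine bundle of rank~$m$ over~$\mathbf P^1$. It is therefore irreducible of dimension at most~$m+1$, and~$I$ has the generic height~$2m-1$. Since $2\leq 2m-1$, the complexes of Eagon--Northcott type in~\cite[Theorem~A2.10]{Eis} are free resolutions of length~$2m-1$ of both $\mathcal P/I$ and~$\Sym^2\mathcal C$. So both modules have depth~$m+2$ at our point, and their only associated prime is the generic point of the generic fibre. At that prime we have~$N_0\neq0$, because~$c\neq0$. Hence~$\mu$ is there a surjection of free $\mathcal P/I$-modules of rank one. It follows that~$\mu$ is injective, and that its cokernel has depth and dimension $m+1=n+3$.

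The resolutions and the map~$\mu$ are defined for any~$\Lambda$ and commute with reduction modulo~$\m_\Lambda$. The general case follows from the local criterion of flatness.
\end{proof}

\begin{remark}\label{remark:compare}
Let~$\Lambda=\OL$ and~$w\nmid p$. Away from the scalar representations, $\Rmk_w[1/p]$ is formally smooth over the scheme $c_1z_1+c_2z_2=0$. That scheme is reduced in characteristic zero, where the ideal~$(c_1,c_2)$ has only simple zeros. So~$\Rmk_w$ is flat and reduced, and is determined by its points in characteristic zero. This identifies it with the corresponding modified ring of~\cite[\S2]{Cal}. We shall not use this remark.
\end{remark}

\subsection{Hilbert modular forms}\label{section:forms}
Let $U=U^p\GL_2(\OL_{F,p})$ be a sufficiently small level. Let~$Y=Y_U$ be the smooth Pappas--Rapoport model over~$\OL$ of the Hilbert modular variety, and let~$\omega$ be the line bundle of parallel weight one. For an $\OL$-module~$M$, let $S_\kappa(U,M)\subset H^0(Y,\omega^\kappa\otimes M)$ be the module of cusp forms. For general~$U^p$ we define it by taking invariants from a small normal subgroup. We use the following standard facts, for which see~\cite{DW,D1,D3}.

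\begin{enumerate}
\item[(F1)] Suppose that~$U$ contains the integral upper unipotent matrices. A cusp form~$f$ has Fourier coefficients~$a(y,f)$, indexed by finite ideles and supported on integral ones. They determine~$f$, and if they lie in a submodule~$M'\subset M$ then $f\in S_\kappa(U,M')$. For~$u$ prime to~$p$, the matrix $\diag(u,1)$ acts on them by translation, up to a power of~$|u|$. At level~$U_1(\n)$ they depend only on the ideal~$\fa$ of~$y$, and
\begin{equation}\label{eq:hecke}
a(\fa,T_wf)=a(\fa w,f)+\Nm w^{\kappa-1}a(\fa w^{-1},\langle w\rangle f).
\end{equation}
This holds also for~$w\mid p$; the second term is omitted if~$w\mid\n$.
\item[(F2)] If $(p-1)p^{m-1}$ divides~$\kappa-1$, then a power of the Hasse invariant lifts to a section~$h$ of~$\omega^{\kappa-1}$ modulo~$p^m$ with $q$-expansion~$1$. It is invertible on the ordinary locus. Multiplication by~$h$ commutes with the Hecke action away from~$p$.
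\item[(F3)] If~$U$ is sufficiently small and~$\kappa$ is sufficiently large, then $S_\kappa(U,\OL/p^m)=S_\kappa(U,\OL)/p^m$.
\end{enumerate}

Let~$\pi$ be a newform of parallel weight~$\kappa\geq2$. Its Galois representation~$\rho_\pi$ satisfies local--global compatibility at all finite places (see~\cite{Ski}). Suppose that~$\rho_\pi$ lifts~$\rhobar$. For~$w\nmid p$, put
$$L_w(\pi,X)=\det\bigl(1-X\Frob_w\mid(\rho_\pi)_{I_w}\bigr).$$
Reduction preserves the Swan conductor, so the conductor exponent of~$\pi_w$ is $\sw_w+2-\deg L_w(\pi,X)$. By the theory of oldforms, the $U_1(\n)$-invariants of~$\pi_w$ are identified, by means of the generating series of their Fourier coefficients, with
\begin{equation}\label{eq:old}
\left\{\frac{Q(X)}{L_w(\pi,X)}\right\},\qquad\text{where }
\begin{cases}\deg Q\leq\deg L_w(\pi,X)&\text{if }w\in S,\\ \deg Q<\deg L_w(\pi,X)&\text{if }w\in P.\end{cases}
\end{equation}
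The operator~$U_w$ acts by shifting the coefficients.

\subsection{Hecke algebras}
We allow~$\T_\m=0$ until~$\m$ is known to be a proper ideal.

\begin{prop}\label{prop:surj}
There is a surjection $R\to\T_\m$ as in Theorem~\ref{theorem:main}.
\end{prop}

\begin{proof}
Choose a sufficiently small $U\subset U_1(\n)$ by adding level at auxiliary places prime to~$p\n$. Given~$m$, facts~(F2) and~(F3) embed $S_1(\n,\OL/p^m)$ in $S_\kappa(U,\OL)/p^m$ for a suitable~$\kappa$. Let~$\T'$ be the Hecke algebra of~$S_\kappa(U,\OL)$ away from~$p$ and the auxiliary places, localized at the ideal defined in the same way as~$\m$. It is $\OL$-flat and carries a totally odd deformation~$\rho'$ of~$\rhobar$.

By~\eqref{eq:old}, on the $\pi$-isotypic part, $U_w$ is a root of the characteristic polynomial of~$\Frob_w$ on~$(\rho_\pi)_{I_w}$ if~$w\in P$, and of~$X$ times that polynomial if~$w\in S$. The eigenvalues of~$\Frob_w$ are units, so $U_w=0$ in~$\T'$ for~$w\in S$. For~$w\in P$, the character $\Frob_w\mapsto U_w$ is a marking of~$\rho'|G_w$, since~\eqref{eq:mark} may be checked after inverting~$p$.

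Now let~$m$ and the auxiliary places vary. We obtain a totally odd deformation over~$\T_\m$ which is marked at~$P$. At each~$w\nmid p\n$ it is unramified, and~$\Frob_w$ has characteristic polynomial $X^2-T_wX+\langle w\rangle$. The same is true at~$w\mid p$: this is the main theorem of~\cite{DDW}, or of~\cite{CS} if~$F=\Q$, applied at a suitable multiple of~$\n$. The resulting map $R\to\T_\m$ has every generator in its image.
\end{proof}

\section{Modularity lifting theorems in weight~\texorpdfstring{$\kappa$}{kappa}}

Fix an integer~$\kappa\geq3$ with $\kappa\equiv1\bmod(p-1)$. Sections~\ref{section:reduce}--\ref{section:patch} prove the following theorem, and~\S\ref{section:integral} deduces an integral statement from it.

\begin{theorem}\label{theorem:lifting}
Let~$V$ be~$\OL$ or~$k[[X]]$. Let $\rho:G_F\to\GL_2(V)$ be a continuous totally odd lift of~$\rhobar$, ramified at finitely many places. Suppose that $\eps^{1-\kappa}\det\rho$ has finite order and that~$\rho|G_v$ has a marking for each~$v\mid p$.
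\begin{enumerate}
\item If~$V=\OL$, then~$\rho$ comes from a newform of parallel weight~$\kappa$.
\item If~$V=k[[X]]$, then~$\rho$ has finite image.
\end{enumerate}
\end{theorem}

Several devices in the proof are borrowed. We use Taylor's Ihara avoidance~\cite{Tay}. The varying determinant and the Kummer extension at~$p=2$ come from~\cite{KW}, and the treatment of isotropy groups from~\cite{SW,KW}. We patch with an ultrafilter~\cite{Sch}. As in~\cite{Pan,NT}, the ranks of the modules are unbounded, and discriminants of Frobenius elements are used to remove the forms which are new at the auxiliary primes.

\subsection{Reductions}\label{section:reduce}
Let~$\mathcal G$ be the Zariski closure of the image of~$\rho$. By irreducibility, either $\mathcal G\supset\SL_2$ or~$\mathcal G^\circ$ is a torus. Suppose that~$\mathcal G^\circ$ is a torus and~$V=k[[X]]$. Then an open subgroup of~$G_F$ acts through two characters which have finite order on every inertia group, and the image is finite by class field theory. So when~$V=k[[X]]$ we assume that $\mathcal G\supset\SL_2$, and seek a contradiction.

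Let~$\nu$ be the largest integer with $\zeta_{p^\nu}+\zeta_{p^\nu}^{-1}\in F$. By solvable descent, we may replace~$F$ by a solvable totally real extension which is linearly disjoint from $\overline F^{\ker\rhobar}(\zeta_{p^\infty})$. This preserves~$\nu$ and~(H2). Such extensions exist with prescribed completions at finitely many places~\cite[Lemma~4.1.2]{CHT}, because the field to be avoided has only finitely many minimal subextensions. We apply base change to the form in~(H1), move to weight~$\kappa$ in a Hida family~\cite{Wil}, and apply base change again. An ordinary form of weight~$\kappa\geq3$ is not special above~$p$, so we may assume the following.
\begin{enumerate}
\item The degree~$d$ is even, and~$\rhobar$ comes from a newform~$\pi_0$ of weight~$\kappa$ which is unramified and ordinary above~$p$.
\item For~$v\mid p$, the representation~$\rhobar|G_v$ is trivial, and~$\rho|G_v$ and~$\rho_{\pi_0}|G_v$ have determinant~$\eps^{\kappa-1}$.
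\item Let~$T$ be the set of places~$w\nmid p$ where~$\rho$ or~$\rho_{\pi_0}$ ramifies. For~$w\in T$, both are unipotent on~$I_w$, the representation~$\rhobar|G_w$ is trivial, and $\Nm w\equiv1\bmod p^{\nu+2}$.
\end{enumerate}
Let~$\Sigma$ consist of~$T$ and the places above~$p\infty$, and let~$s$ be the number of places above~$p$. Put~$e=1$ if~$p=2$ and~$e=0$ otherwise.

\subsection{Auxiliary primes}
If~$p$ is odd, let $\Ft=F(\zeta_{p^\infty})$. If~$p=2$, let $y=2+\zeta_{2^\nu}+\zeta_{2^\nu}^{-1}$, a totally positive $2$-unit which is not a square in~$F$, and let $\Ft=F(\zeta_{2^\infty},y^{1/2^\infty})$. Put $\Gamma=\mathrm{Gal}(\Ft/F)$.

When~$p=2$, the extension $F(i,y^{1/4})/F$ is non-abelian. It follows that~$F(\zeta_{2^\infty})$ is the maximal abelian subextension of~$\Ft$, so $\Gamma^{\mathrm{ab}}\simeq\Z/2\times\Z_2$. If~$\rhobar$ became reducible over~$\Ft$, then by Clifford theory it would do so over a quadratic subextension, contrary to~(H2). For every~$p$, therefore, $\rhobar|G_{\Ft}$ is absolutely irreducible. Writing~$\ad$ for the four-dimensional adjoint representation of~$\rhobar$, we have
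\begin{equation}\label{eq:e}
h^0(G_F,\ad(1))=e,\qquad h^1(\Gamma,k(1))=2e.
\end{equation}

\begin{lemma}\label{lemma:sigma}
There are elements $\sigma_1,\dots,\sigma_r\in G_{\Ft}$, with $r\geq d+s$, such that:
\begin{enumerate}
\item each~$\rhobar(\sigma_i)$ is non-scalar, and each~$\rho(\sigma_i)$ has distinct eigenvalues;
\item if $\xi\in H^1(G_{F,\Sigma},\ad(1))$ and $\xi(\sigma_i)\in(\sigma_i-1)\ad$ for all~$i$, then $\xi\in H^1(\Gamma,k(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let~$\xi$ be a class outside~$H^1(\Gamma,k(1))$. By inflation--restriction, it defines a non-trivial first order deformation of~$\rhobar|G_{\Ft}$. By Carayol's theorem, $\tr(\xi(\sigma)\rhobar(\sigma))\neq0$ for some $\sigma\in G_{\Ft}$. If~$\rhobar(\sigma)$ is scalar, then~$\tr\xi$ is a non-zero homomorphism on~$G_{\Ft}$. A group is not the union of two proper subgroups, so in that case $\tr\xi(\sigma)\neq0$ for some other~$\sigma$ with~$\rhobar(\sigma)$ non-scalar. In both cases we have found~$\sigma$ with~$\rhobar(\sigma)$ non-scalar and $\xi(\sigma)\notin(\sigma-1)\ad$. These conditions are open.

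If~$\mathcal G^\circ$ is a torus, then~$V=\OL$, so~$\rho(\sigma)$ is semisimple and has distinct eigenvalues. Otherwise, since~$\Gamma$ is solvable, the image of every open subgroup of~$G_{\Ft}$ has Zariski closure containing~$\SL_2$. The discriminant does not vanish identically on a coset of~$\SL_2$, so we can move~$\sigma$ slightly to make the eigenvalues distinct. As~$H^1$ is finite, finitely many such elements suffice, and we may repeat them to make~$r$ large.
\end{proof}

For each~$n\geq1$, choose by Chebotarev a set $Q_n=\{q_{n,1},\dots,q_{n,r}\}$ of~$r$ places outside~$\Sigma$, with $\Frob_{q_{n,i}}\to\sigma_i$ in~$G_{F,\Sigma}$ as~$n\to\infty$. We take the approximation so close that:
\begin{itemize}
\item $\rhobar$ and all cocycles $G_{F,\Sigma}\to\ad(1)$ agree on~$\Frob_{q_{n,i}}$ and~$\sigma_i$;
\item $\Nm q\equiv1\bmod p^{n+\nu}$ for~$q\in Q_n$;
\item if~$p=2$, then~$-1$ and~$y$ are $2^{n+\nu}$-th powers modulo each~$q\in Q_n$.
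\end{itemize}

For a finite set~$Q$, let~$C_Q$ be the Galois group of the maximal abelian $p$-extension of~$F$ which is unramified outside~$Q$ and split above~$p\infty$. The kernel of $C_{Q_n}\to C_\emptyset$ is the $p$-part of $\prod_{q\in Q_n}k(q)^\times/\OL_F[1/p]^\times$. The image of~$\OL_F[1/p]^\times$ in the quotient $(\Z/p^{n+\nu})^r$ of~$\prod k(q)^\times$ is generated by $d+s-1-e$ elements; for~$p=2$ this uses that~$-1$ and~$y$ are independent modulo squares. So the kernel surjects onto $(\Z/p^{n+\nu})^t$, where
$$t=r-d-s+1+e.$$
Fix such a surjection, and let~$C_n$ be the resulting extension of~$C_\emptyset$ by~$(\Z/p^n)^t$. Let $\Delta_n\simeq(\Z/p^n)^r$ be the quotient of~$\prod k(q)^\times$ by $p^n$-th powers, and put
$$H_n=\ker(\Delta_n\times C_n\to C_\emptyset)\simeq(\Z/p^n)^{r+t}.$$

\subsection{Deformation rings}
Let~$\zeta\in\OL$ be either~$1$ or a primitive $p^2$-th root of unity. Consider the following rings of local lifts.
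\begin{itemize}
\item For~$v\mid p$, the ring~$\Rmk_v$ with~$\Lambda=\OL$ and $\psi=\eps^{\kappa-1}$.
\item For~$w\mid\infty$, the ring of lifts of complex conjugation with trace~$0$ and determinant~$-1$.
\item For~$w\in T$, the ring of lifts for which a fixed generator of tame inertia has characteristic polynomial $(X-\zeta)(X-\zeta^{-1})$.
\end{itemize}
Let~$R^\zeta_\infty$ be the power series ring in~$2r+e$ variables over their completed tensor product. Let~$R^\zeta_Q$ classify deformations of~$\rhobar$ unramified outside~$\Sigma\cup Q$, with these conditions and markings at~$\Sigma$. We impose nothing at~$Q$ and do not fix the global determinant. Modulo~$\varpi$, these rings are independent of~$\zeta$. Adding frames at~$\Sigma$ to~$R_Q^\zeta$ gives $R^\zeta_Q[[z]]$, where $z=(z_1,\dots,z_j)$ and $j=4|\Sigma|-1$.

By the Greenberg--Wiles formula, the unrestricted framed ring for~$\Sigma\cup Q_n$ is generated over the unrestricted local rings at~$\Sigma$ by
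$$h^1_\perp-h^0(G_F,\ad(1))+\sum_{q\in Q_n}h^0(G_q,\ad(1))$$
elements. Here~$h^1_\perp$ is the dimension of the space of classes in $H^1(G_{F,\Sigma},\ad(1))$ which vanish at~$Q_n$. The centralizer of a non-scalar matrix has dimension two. By Lemma~\ref{lemma:sigma} and~\eqref{eq:e}, the number of generators is therefore at most~$2r+e$. We obtain surjections
$$R^\zeta_\infty\to R^\zeta_{Q_n}[[z]]$$
whose reductions modulo~$\varpi$ are independent of~$\zeta$.

\begin{lemma}\label{lemma:components}
Every irreducible component of~$\Spec R^\zeta_\infty$ has dimension $D=1+r+t+j$ and generic point of characteristic zero. If~$\zeta\neq1$, there is only one component. If~$\zeta=1$, each component contains a point of characteristic~$p$ which lies on no other component.
\end{lemma}

\begin{proof}
This is familiar from~\cite{Tay}; we give an argument which includes~$p=2$. At an infinite place we have a completion of the quadric $a^2+bc=1$. Its special fibre is geometrically normal, so the ring is flat and geometrically integral of relative dimension two.

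For~$v\mid p$, the ring is flat of relative dimension $3+[F_v:\Q_p]$ by Lemma~\ref{lemma:CM}. At a point of characteristic zero we have~$\chi\neq\chi'$ and $H^2(G_v,\chi'/\chi)=0$, because~$\kappa\geq3$. So the generic fibre is smooth. A point over a finite extension~$\OL'$ has the form $g\left(\begin{smallmatrix}\chi'&b\\0&\chi\end{smallmatrix}\right)g^{-1}$, with $g\in\GL_2(\OL')$ and~$b$ residually zero. Letting~$g$ vary and scaling~$b$, we join it to a diagonal point by a family over the $p$-adic completion of~$\GL_2\times\A^1$. The diagonal points form a disc. Hence the generic fibre is geometrically irreducible.

For~$w\in T$, the ring is a completion of the scheme of pairs~$(\phi,\tau)$, with $\phi\tau\phi^{-1}=\tau^{\Nm w}$ and~$\tau$ of the given characteristic polynomial. Every geometric point is conjugate to a pair
$$\phi=\begin{pmatrix}a&x\\0&b\end{pmatrix},\qquad\tau=\begin{pmatrix}\zeta&u\\0&\zeta^{-1}\end{pmatrix}.$$
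Such pairs are subject to one equation, which is $(a-b)u=(\zeta-\zeta^{-1})x$ if~$\zeta\neq1$ and $(a-b\,\Nm w)u=0$ if~$\zeta=1$. Both equations define flat $\OL$-schemes, so no component lies in characteristic~$p$. If~$\zeta\neq1$, the generic fibre is smooth of dimension four. If~$\zeta=1$, it is the union of two smooth loci of dimension four, given by~$u=0$ and by $a=b\,\Nm w$. In the completion, each of these three loci is geometrically connected, by the scaling argument above. Finally, when~$\zeta=1$, the closure of the first locus has a $k[[X]]$-point where~$\phi$ has distinct eigenvalues, and the closure of the second has one where~$\tau\neq1$. Neither point lies on the other component.

By~\cite[Lemma~3.3]{BLGHT}, the components of~$\Spec R^\zeta_\infty$ correspond to choices of one component at each place. Their dimension is $1+2d+(3s+d)+4|T|+2r+e=D$, and the lemma follows.
\end{proof}

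\subsection{Automorphic forms}
Let~$\mathbf B$ be the quaternion algebra over~$F$ ramified exactly at the infinite places. Write~$\A$ for the finite adeles of~$F$, identify $(\mathbf B\otimes\A)^\times$ with~$\GL_2(\A)$, and put $K_n=U_0(TQ_n)\A^\times/F^\times$. Let $L=\bigotimes_{F\to E}\Sym^{\kappa-2}\OL^2$, made into a $K_n$-module by means of the central character of~$\pi_0$. For $u\in U_0(TQ_n)$, write $a_w,d_w$ for the diagonal entries of~$u_w$. For~$w\in T$, let~$\zeta_w$ be the character of~$k(w)^\times$ which sends the image of our tame generator to~$\zeta$. Define characters of~$K_n$, for $x\in\A^\times$, by
$$\theta_\zeta(ux)=\prod_{w\in T}\zeta_w(a_w/d_w),\qquad
\theta_n(ux)=\Bigl((a_q/d_q)_{q\in Q_n},\ \mathrm{Art}\bigl(x\textstyle\prod_{q\in Q_n}d_q\bigr)\Bigr)\in\Delta_n\times C_n.$$
Consider the $K_n$-equivariant functions
$$\mathbf B^\times\backslash\GL_2(\A)\to L\otimes\theta_\zeta\otimes\OL[\Delta_n\times C_n].$$
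The operators~$T_w$, $w\notin T\cup Q_n$, generate a reduced algebra of endomorphisms of this module over $\OL[\Delta_n\times C_n]$. Localize at the ideal given by~$\rhobar$ and by $T_v-1$ for~$v\mid p$. Call the resulting module~$M^\zeta_n$ and the algebra~$\T^\zeta_n$. The Jacquet--Langlands correspondence and local--global compatibility give a map $R^\zeta_{Q_n}\to\T^\zeta_n$, under which~$\chi_v(\Frob_v)$ goes to the unit root of the Hecke polynomial. In the same way, with~$\zeta=1$, no auxiliary primes, and coefficients $L\otimes\OL[C_\emptyset]$, we obtain $R^1_\emptyset\to\T_\emptyset$.

\begin{lemma}\label{lemma:free}
The module~$M^\zeta_n$ is non-zero and free over~$\OL[H_n]$. Its $H_n$-coinvariants form the corresponding module with~$\OL[C_\emptyset]$ in place of $\OL[\Delta_n\times C_n]$. The Hecke module $M^\zeta_n/\varpi$ is independent of~$\zeta$.
\end{lemma}

\begin{proof}
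Before localization, the module is a direct sum of invariants of the coefficients under finite groups~$\Gamma_i\subset K_n$, each of which embeds in~$\mathbf B^\times/F^\times$. An element of order~$p^a$ in~$\mathbf B^\times/F^\times$ forces $\zeta_{p^a}+\zeta_{p^a}^{-1}\in F$, so~$a\leq\nu$. The character~$\theta_\zeta$ is the $p^\nu$-th power of a character of $p$-power order, so it is trivial on~$\Gamma_i$. Hence the reduction modulo~$\varpi$, viewed inside the space of forms with coefficients modulo~$\varpi$, does not depend on~$\zeta$.

Similarly, $\theta_n$ lifts to an extension of~$C_\emptyset$ by $(\Z/p^{n+\nu})^{r+t}$, so $\theta_n(\Gamma_i)\cap H_n=1$. Thus $\Delta_n\times C_n\simeq C_\emptyset\times H_n$ as a $(\Gamma_i\times H_n)$-set. This gives the freeness and the coinvariants. Finally, $\pi_0$ contributes to~$M^1_n$.
\end{proof}

Let $S_\infty=\OL[[\Z_p^{r+t}]][[z]]$. It is regular of dimension~$D$, and we let~$\fa$ be its augmentation ideal. It acts on $M^\zeta_n[[z]]$ through a chosen surjection $\Z_p^{r+t}\to H_n$. Let~$J_n$ be the kernel of $R^\zeta_\infty\to R^\zeta_{Q_n}[[z]]\to R^\zeta_\emptyset$.

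By local--global compatibility, the characteristic polynomial over~$\T^\zeta_n$ of a tame generator at~$q\in Q_n$ is $(X-\gamma_q)(X-\gamma_q')$, where the~$2r$ elements $\gamma_q,\gamma'_q$ generate~$H_n$. This polynomial is congruent to~$(X-1)^2$ modulo~$J_n$. So $(\gamma_q-1)^2$ and $(\gamma_q'-1)^2$ vanish modulo~$J_n$, and
\begin{equation}\label{eq:nilpotent}
\fa^{2r+1}\,\T^\zeta_n[[z]]\subset J_n\,\T^\zeta_n[[z]].
\end{equation}

\subsection{Patching}\label{section:patch}
The patched module need not be finitely generated. We extract a finitely generated module from it by local duality, as in Hochster's theory of solid modules~\cite{Hoc}.

\begin{lemma}\label{lemma:solid}
Let~$(\mathcal R,\mathfrak r)$ be a complete Noetherian local ring of dimension~$D$, and let~$M$ be any $\mathcal R$-module.
\begin{enumerate}
\item Some finite direct sum of copies of~$M$ has a finitely generated quotient~$W$ with $\Ann W=\Ann H^D_{\mathfrak r}(M)$, whose support is a union of irreducible components of~$\Spec\mathcal R$.
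\item Suppose that $M\neq\mathfrak rM$, that~$M$ is a module over a commutative $\mathcal R$-algebra~$\mathcal T$, and that~$\mathfrak r\mathcal T$ contains an $M$-regular sequence of length~$D$. Then $H^i_{\mathfrak r}(M)\neq0$ exactly when~$i=D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Matlis dual of $H^D_{\mathfrak r}(M)=M\otimes H^D_{\mathfrak r}(\mathcal R)$ is $\Hom(M,K)$, where~$K$ is the canonical module. The module~$K$ is finitely generated and its associated primes have dimension~$D$. Take~$W\subset K$ to be the sum of the images of all maps~$M\to K$. This proves~(1).

Elements of~$\mathfrak r\mathcal T$ act locally nilpotently on local cohomology, so induction on the regular sequence gives the vanishing for~$i<D$. If~$H^D_{\mathfrak r}(M)$ also vanished, we would have $\mathcal R/\mathfrak r\otimes^{\mathbf L}M=\mathcal R/\mathfrak r\otimes^{\mathbf L}R\Gamma_{\mathfrak r}(M)=0$, contradicting $M\neq\mathfrak rM$.
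\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:lifting}]
Fix a non-principal ultrafilter~$\mathcal U$ on the positive integers. Let~$M^\zeta$ be the $\m_{S_\infty}$-adic completion of the ultraproduct $\prod_{\mathcal U}M^\zeta_n[[z]]$. By Lemma~\ref{lemma:free}, its quotient by~$\m_{S_\infty}^N$ is free over $S_\infty/\m_{S_\infty}^N$ for every~$N$. So~$M^\zeta$ is the completion of a free $S_\infty$-module, and is flat. It is a module over $\mathcal T=\prod_n\T^\zeta_n[[z]]$, and hence over~$R^\zeta_\infty$. Its reduction modulo~$\varpi$ is independent of~$\zeta$.

Let~$\mathfrak r$ be the maximal ideal of~$R^\zeta_\infty$. By~\eqref{eq:nilpotent} we have $\m_{S_\infty}^{2r+1}\mathcal T\subset\mathfrak r\mathcal T$. It follows that~$\mathfrak r\mathcal T$ contains an $M^\zeta$-regular sequence of length~$D$. It also follows that, for every open ideal $\mathfrak b\subset R^\zeta_\infty$,
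\begin{equation}\label{eq:quotient}
M^\zeta/\mathfrak bM^\zeta=\prod\nolimits_{\mathcal U}M^\zeta_n[[z]]/\mathfrak b.
\end{equation}
In particular $M^\zeta\neq\mathfrak rM^\zeta$. Lemma~\ref{lemma:solid} now gives a non-zero finitely generated module~$W^\zeta$.

We claim that~$W^1$ has full support. Take~$\zeta\neq1$. Then~$W^\zeta$ has full support by Lemma~\ref{lemma:components}. So $W^\zeta/\varpi$ has full support over $R^\zeta_\infty/\varpi=R^1_\infty/\varpi$, which is equidimensional of dimension~$D-1$. The annihilator of $H^{D-1}_{\mathfrak r}(W^\zeta/\varpi)$ in this ring is therefore nilpotent. Top local cohomology is right exact, so the same holds for $H^{D-1}_{\mathfrak r}(M^\zeta/\varpi)=H^{D-1}_{\mathfrak r}(M^1/\varpi)$. This last module embeds in~$H^D_{\mathfrak r}(M^1)$, because~$M^1$ is $\varpi$-torsion free and $H^{D-1}_{\mathfrak r}(M^1)=0$. Hence the support of~$W^1$ contains the special fibre. It is a union of components, so Lemma~\ref{lemma:components} proves the claim.

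From now on~$\zeta=1$. Let $x:R^1_\emptyset\to V$ classify~$\rho$, and let~$b$ lie in the kernel of $R^1_\emptyset\to\T_\emptyset$. We show that~$x(b)=0$. Lift~$b$ to $\tilde b\in R^1_{Q_n}$, let~$\rho_n$ be the universal representation over that ring, and choose $b_n\in R^1_\infty$ lifting
$$\tilde b\prod_{q\in Q_n}\Bigl(\Nm q\cdot(\tr\rho_n(\Frob_q))^2-(1+\Nm q)^2\det\rho_n(\Frob_q)\Bigr).$$
The module $M^1_n[[z]]/\fa$ is $\OL$-free and consists of forms of Iwahori level at~$Q_n$. An eigenform in it which is special at some~$q$ is killed by the factor at~$q$. One which is unramified at every~$q$ is killed by~$\tilde b$. So~$b_n$ kills the module, and~\eqref{eq:nilpotent} gives
$$b_n^{2r+1}M^1_n[[z]]\subset J_nM^1_n[[z]].$$

Let~$x_n$ be the composite $R^1_\infty\to R^1_\infty/J_n=R^1_\emptyset\to V$. By compactness, $x_n$ and~$b_n$ have limits~$x_\infty$ and~$b_\infty$ along~$\mathcal U$. Fix~$N$, and let~$\mathfrak b$ be the kernel of~$x_\infty$ modulo~$\m_V^N$. For $\mathcal U$-almost all~$n$, this ideal contains~$J_n$ and~$b_n-b_\infty$. By~\eqref{eq:quotient}, $b_\infty^{2r+1}$ kills~$M^1/\mathfrak b$, and hence~$W^1/\mathfrak b$. As~$N$ is arbitrary, it kills $W^1\otimes_{x_\infty}V$, which has positive rank by the claim. Therefore
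$$0=x_\infty(b_\infty)=x(b)\prod_{i=1}^r\bigl((\tr\rho(\sigma_i))^2-4\det\rho(\sigma_i)\bigr).$$
The product is non-zero by Lemma~\ref{lemma:sigma}, so~$x(b)=0$.

Thus~$x$ factors through a subring of~$\T_\emptyset$, which is finite over~$\OL$. If~$V=\OL$, then~$\rho$ is modular. If~$V=k[[X]]$, then~$\tr\rho$ takes finitely many values, which contradicts $\mathcal G\supset\SL_2$.
\end{proof}

\subsection{The universal eigenform}\label{section:integral}
We return to the field~$F$ and the sets~$S$ and~$P$ of the introduction. By~(H2), there is a place~$w_0\nmid p\n$ such that $\Nm w_0\equiv1\bmod p$ and~$\rhobar(\Frob_{w_0})$ has distinct eigenvalues. As at any Taylor--Wiles prime, every deformation of~$\rhobar|G_{w_0}$ is a sum $\mu_1\oplus\mu_2$ of tame characters. Allowing ramification at~$w_0$ removes a global obstruction from the proof of Proposition~\ref{prop:flat}.

Let~$C$ be the Galois group of the maximal abelian $p$-extension of~$F$ unramified outside~$\n w_0\infty$; it is finite. Let $\psi_0:G_F\to\OL[C]^\times$ be the product of the tautological character and the Teichm\"uller lift of~$\det\rhobar$. Let~$\Lambda$ be the quotient of~$\OL[C]$ by the relations $\psi_0(c)=(-1)^\kappa$, for all complex conjugations~$c$. In this subsection we assume that
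\begin{equation}\label{eq:flat}
\Lambda\text{ is flat over }\OL.
\end{equation}
This always holds if~$p$ is odd, and if~$p=2$ and~$\kappa$ is even. If~$p=2$ and~$\kappa$ is odd, it holds unless the product of an odd number of complex conjugations is trivial in~$C$.

Choose a marking~$\chibar_v$ of~$\rhobar|G_v$ for each~$v\mid p$. Let~$R_\kappa$ be the $\Lambda$-algebra which classifies totally odd deformations~$\rho$ of~$\rhobar$, unramified outside~$p\n w_0$ and of determinant $\psi=\psi_0\eps^{\kappa-1}$, together with markings~$\chi_w$ lifting~$\chibar_w$ for~$w\in P$ and for~$w\mid p$. Put $\alpha_w=\chi_w(\Frob_w)$.

\begin{prop}\label{prop:flat}
The ring~$R_\kappa$ is finite and flat over~$\OL$.
\end{prop}

\begin{proof}
The ring~$R_\kappa$ is finite over the closed subalgebra generated by traces. If $R_\kappa/\varpi$ had positive dimension, then normalizing a one-dimensional quotient would give a representation over some~$k'[[X]]$ with infinite image. This is excluded by Theorem~\ref{theorem:lifting}, so~$R_\kappa$ is finite.

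Let~$G$ be the Galois group of the maximal extension unramified outside $p\n w_0\infty$. Let~$\Sigma$ now consist of~$P$ and the places above~$p\infty$. Let~$R_\Sigma$ be the completed tensor product over~$\Lambda$ of the rings of all local lifts of determinant~$\psi$ at~$\Sigma$. Let~$R'$ classify lifts~$\rho$ of~$\rhobar$ to~$G$ with determinant~$\psi$, together with residually trivial matrices $g_w\in\SL_2$ for~$w\in\Sigma$. The representations $g_w^{-1}\rho g_w|G_w$ make~$R'$ an $R_\Sigma$-algebra. Consider the mapping fibre
$$\mathcal K^i=C^i(G,\ad^0)\oplus\bigoplus_{w\in\Sigma}C^{i-1}(G_w,\ad^0).$$
The relative tangent space of~$R'$ is~$Z^1(\mathcal K)$, and the obstructions lie in~$H^2(\mathcal K)$. So~$R'$ has a presentation over~$R_\Sigma$ with $\dim Z^1(\mathcal K)$ generators and $b=h^2(\mathcal K)$ relations.

Since~$\Sigma$ omits~$w_0$, Poitou--Tate duality shows that $H^2(G,\ad^0)\to\bigoplus_\Sigma H^2(G_w,\ad^0)$ is surjective. The global and local Euler characteristic formulas then give
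$$h^0(\mathcal K)-h^1(\mathcal K)+h^2(\mathcal K)=\sum_{w\mid\infty}\bigl(h^0(G_w,\ad^0)-3\bigr)+3d-\sum_{w\mid\infty}h^0(G_w,\ad^0)=0.$$
Hence $\dim Z^1(\mathcal K)=b+3$.

Let~$\Rloc$ be the completed tensor product over~$\Lambda$ of the rings~$\Rmk_w$ at the finite places of~$\Sigma$ and of the quadrics at the infinite places. By Lemma~\ref{lemma:CM} and~\eqref{eq:flat}, it is Cohen--Macaulay of dimension $1+3|\Sigma|$. Base change from~$R_\Sigma$ gives
$$R_\kappa[[z_1,\dots,z_{3+3|\Sigma|}]]\simeq\Rloc[[x_1,\dots,x_{b+3}]]/(f_1,\dots,f_b).$$
The left side has dimension $3+3|\Sigma|$ modulo~$\varpi$. So $f_1,\dots,f_b,\varpi$ is part of a system of parameters in a Cohen--Macaulay ring. It is therefore a regular sequence, and~$R_\kappa$ is flat.
\end{proof}

Define polynomials over~$R_\kappa$ by
$$L_w(X)=\begin{cases}
1&w\in S,\\
1-\alpha_wX&w\in P,\\
(1-\alpha_wX)\bigl(1-\Nm w^{\kappa-1}\psi_0(\Frob_w)\alpha_w^{-1}X\bigr)&w\mid p,\\
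\det(1-X\rho(\Frob_w))&w\nmid p\n w_0.
\end{cases}$$
For~$w\neq w_0$ and $y\in F_w^\times$, let~$a_w(y)$ be the coefficient of $X^{\mathrm{ord}_w(y)}$ in~$L_w(X)^{-1}$. Regard~$\mu_1$ and~$\mu_2$ as characters of~$F_{w_0}^\times$, with uniformizers corresponding to arithmetic Frobenius. Let $U'\subset U_1(\n)$ be the subgroup of matrices which are upper unipotent modulo~$w_0$.

\begin{prop}\label{prop:universal}
For~$i=1,2$ there is a form $\mathbf f_i\in S_\kappa(U',R_\kappa)$ with nebentypus~$\psi_0$ such that, for all integral ideles~$y$,
$$a(y,\mathbf f_i)=\mu_i(y_{w_0})\prod_{w\neq w_0}a_w(y_w).$$
\end{prop}

\begin{proof}
By Proposition~\ref{prop:flat}, $R_\kappa$ embeds in the Artinian ring $R_\kappa\otimes_\OL\Qpbar$. By~(F1), it suffices to construct the forms over each local factor~$B$ of that ring. By Theorem~\ref{theorem:lifting}, the representation over the residue field of~$B$ is~$\rho_\pi$ for a newform~$\pi$ of weight~$\kappa$.

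For~$v\mid p$, the characters~$\chi_v$ and~$\chi_v'$ are distinct modulo~$\m_B$. So~$\rho_B|G_v$ is an extension of an unramified character by an unramified twist of~$\eps^{\kappa-1}$. As~$\kappa\geq3$, it is crystalline~\cite{PR}. In particular~$\pi_v$ is unramified, and its Euler factor is given by~$L_v$ modulo~$\m_B$.

By~\cite[Theorem~5.4]{NT}, we have $H^1_f(F,\ad\,\rho_\pi)=0$ unless~$\pi$ has complex multiplication by a subfield of~$F(\zeta_{p^\infty})$. That case is excluded by~(H2). Since~$\pi$ is generic at all finite places, $H^1_f=H^1_g$ (see~\cite[\S1]{NT}). So~$\rho_\pi$ has no non-trivial de Rham deformation to the dual numbers. If the subalgebra of~$B$ generated by traces were larger than~$\Qpbar$, it would have a quotient giving such a deformation. Hence $\rho_B\simeq\rho_\pi\otimes B$. It follows that the characters~$\mu_i$, and the polynomials~$L_w$ for~$w\notin P$, have values and coefficients in~$\Qpbar$.

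It remains to check that each local factor of the proposed Fourier coefficient lies in the Kirillov model of~$\pi_w\otimes B$ and has the right level. This is clear for $w\nmid\n w_0$, and follows from~\eqref{eq:old} for~$w\in S$. Let~$w\in P$. If~$\rho_\pi$ is unramified at~$w$, then~$\alpha_w$ is a root of the characteristic polynomial of Frobenius. Otherwise~$\rho_B|G_w$ has a free rank one quotient with character~$\chi_w$. In both cases $1-\alpha_wX$ divides $L_w(\pi,X)$ in~$B[X]$, and~\eqref{eq:old} applies again. Finally, $\pi_{w_0}$ is the tame principal series attached to~$\mu_1$ and~$\mu_2$. In its Kirillov model, the restriction of~$\mu_i$ to the integers is the twist by~$\mu_i$ of a $U_1(w_0)$-invariant vector of $\pi_{w_0}\otimes\mu_i^{-1}$, and so is $U'$-invariant.
\end{proof}

\section{Katz modular forms of weight one}

Let $Y=Y_U$ with~$U$ sufficiently small, and let~$\Ybar$ be its special fibre. For~$v\mid p$, let $Z_v\subset\Ybar$ be the reduced locus of points which are not ordinary at~$v$. Put $Y^{\mathrm{ord}}=Y\setminus\bigcup Z_v$. The operators~$T_v$ act on sections over~$Y^{\mathrm{ord}}$, as we recall below.

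\begin{theorem}\label{theorem:classical}
Let~$A$ be an Artinian local $\OL$-algebra with residue field~$k$, and let $f\in H^0(Y^{\mathrm{ord}},\omega\otimes A)$. Suppose that for every~$v\mid p$ there is $\lambda_v\in A$ with $T_vf=\lambda_vf$. Then~$f$ extends uniquely to~$Y$.
\end{theorem}

\subsection{The correspondence at~\texorpdfstring{$v$}{v}}
Fix~$v\mid p$ and write~$Z=Z_v$. Let~$\Theta$ be the set of embeddings~$F_v\to E$. Let~$Y_0$ be the model of Iwahori level at~$v$, with its projective degeneracy maps $\pi_1,\pi_2:Y_0\to Y$. We recall its geometry from~\cite[\S3]{RX}, \cite[\S3]{ERX}, \cite[\S\S4,~6]{D1} and~\cite[Theorem~A and~\S4.1]{D2}.

\begin{enumerate}
\item[(G1)] There are a cyclic permutation~$\sigma$ of~$\Theta$, integers $n_\theta\in\{1,p\}$ which are not all~$1$, and partial Hasse invariants $H_\theta:\omega_\theta\to\omega_{\sigma^{-1}\theta}^{n_\theta}$ on~$\Ybar$. Their divisors~$Z_\theta$ are smooth and have no common components, and $Z=\sum_\theta Z_\theta$.
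\item[(G2)] The scheme~$Y_0$ is a flat local complete intersection over~$\OL$, and there is a canonical isomorphism $\pi_2^*\omega\simeq\pi_1^!\omega$. In weight one, $T_v$ is the composite of pullback by~$\pi_2$, this isomorphism, and the trace of~$\pi_1$.
\item[(G3)] On~$\Ybar_0$, the universal isogeny and its complementary isogeny induce maps $x_\theta:\pi_2^*\omega_\theta\to\pi_1^*\omega_\theta$ and $y_\theta:\pi_1^*\omega_\theta\to\pi_2^*\omega_\theta$ with $x_\theta y_\theta=0$. \'Etale locally at a point, $\Ybar_0$ is the product of a smooth scheme with the nodal curves $x_\theta y_\theta=0$, for those~$\theta$ such that both maps vanish at the point. In particular it is reduced.
\item[(G4)] The locus where all~$x_\theta$ vanish is the image of a section~$s_1$ of~$\pi_1$ over~$\Ybar$, given by the partial Frobenius isogeny. Symmetrically, the locus where all~$y_\theta$ vanish is the image of a section~$s_2$ of~$\pi_2$. Both~$s_1^*y_\theta$ and~$s_2^*x_\theta$ are induced by the partial Verschiebung, and have divisor~$Z_\theta$. The maps $\Phi_1=\pi_2s_1$ and $\Phi_2=\pi_1s_2$ are finite, flat and surjective. All other components of~$\Ybar_0$ lie over~$Z$.
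\end{enumerate}

Isogenies commute with the Hasse invariants, so $\pi_2^*H_\theta\cdot y_\theta=y_{\sigma^{-1}\theta}^{n_\theta}\cdot\pi_1^*H_\theta$, and symmetrically for~$x_\theta$. Pulling back by~$s_i$ gives
\begin{equation}\label{eq:frob}
\Phi_i^*Z_\theta=n_\theta Z_{\sigma^{-1}\theta}\qquad(i=1,2).
\end{equation}
In particular $\Phi_i^*Z\geq Z$. In the local model of~(G3), the annihilator of the ideal~$(x_\theta)_\theta$ is generated by~$\prod y_\theta$, and symmetrically. Hence $s_i^!\mathcal L=(s_i^*\mathcal L)(-Z)$ for any line bundle~$\mathcal L$ on~$\Ybar_0$. Restricting the isomorphism of~(G2) along~$s_1$ and~$s_2$, we obtain on~$\Ybar$
\begin{equation}\label{eq:UV}
\Phi_1^*\omega\simeq\omega(Z),\qquad\Phi_2^!\omega\simeq\omega(-Z).
\end{equation}

\subsection{Polar parts}
Let~$W\subset Y$ be the complement of some of the~$Z_{v'}$ with~$v'\neq v$. Ordinarity at a place is invariant under isogeny, so~$W$ and~$Z$ have the same set-theoretic preimages under~$\pi_1$ and~$\pi_2$. For any $\OL$-module~$M$, the recipe in~(G2) therefore defines~$T_v$ on each term of the exact sequence
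\begin{equation}\label{eq:local}
0\to H^0(W,\omega\otimes M)\to H^0(W\setminus Z,\omega\otimes M)\to H^1_Z(W,\omega\otimes M).
\end{equation}
The maps are equivariant and functorial in~$M$. The functor $M\mapsto H^1_Z(W,\omega\otimes M)$ is left exact, because $H^0_Z$ vanishes. Since~$Y$ and~$Y_0$ are flat, the operator for~$M=k$ is given by the same recipe on special fibres.

\begin{lemma}\label{lemma:poles}
For every~$\lambda\in k$, the operator $T_v-\lambda$ is injective on $H^1_Z(W,\omega\otimes k)$.
\end{lemma}

\begin{proof}
We work on the special fibre of~$W$. An element of~$H^1_Z(\omega)$ is a polar part, that is, a section of $\omega(\infty Z)/\omega$. Using~\eqref{eq:UV}, define operators on local sections of~$\omega(\infty Z)$: let~$\mathsf V$ be pullback by~$\Phi_1$, and let~$\mathsf U$ be the trace of~$\Phi_2$. For a divisor~$\mathcal D$ supported on~$Z$, the operator~$\mathsf V$ comes from an isomorphism $\Phi_1^*(\omega(\mathcal D))\simeq\omega(\Phi_1^*\mathcal D+Z)$, and~$\mathsf U$ carries $\omega(\Phi_2^*\mathcal D-Z)$ into~$\omega(\mathcal D)$. Both carry~$\omega$ into~$\omega(Z)$, so they induce maps $H^1_Z(\omega)\to H^1_Z(\omega(Z))$. Let~$\iota$ be the natural map between these groups. We claim that
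\begin{equation}\label{eq:congruence}
\iota\circ T_v=\mathsf V+\mathsf U.
\end{equation}

The three maps are induced by three morphisms $\pi_2^*\omega\to\pi_1^!(\omega(Z))$ of line bundles on~$\Ybar_0$. For $\iota\circ T_v$, the morphism~$u$ is the isomorphism of~(G2) multiplied by the pullback under~$\pi_1$ of the equation of~$Z$. For~$\mathsf V$ and~$\mathsf U$, by transitivity of the trace, the morphisms are
$$u_i:\pi_2^*\omega\to s_{i*}s_i^*\pi_2^*\omega\to s_{i*}s_i^!\pi_1^!(\omega(Z))\to\pi_1^!(\omega(Z))\qquad(i=1,2).$$
Here $s_i^!\pi_1^!(\omega(Z))\simeq(s_i^*\pi_2^*\omega)((\pi_1s_i)^*Z-Z)$, and the middle arrow is the natural inclusion. Over the complement of~$Z$, the scheme~$\Ybar_0$ is the disjoint union of the images of~$s_1$ and~$s_2$, and $u=u_1+u_2$ there by construction. At the generic point of any other component, all three morphisms vanish; for~$u$ this is because the component lies over~$Z$. As~$\Ybar_0$ is reduced, $u=u_1+u_2$ everywhere. This proves~\eqref{eq:congruence}.

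Suppose that $T_v\wp=\lambda\wp$ with~$\wp\neq0$. Let $a_\theta\geq0$ be the largest order of pole of~$\wp$ along a component of~$Z_\theta$, and let $a=\max a_\theta$. Since~$\Ybar$ is smooth, $a\geq1$. Choose~$\theta$ with $a_{\sigma\theta}=a$. By~\eqref{eq:frob}, the orders of pole along~$Z_\theta$ are as follows:
\begin{itemize}
\item $\mathsf V\wp$ has order exactly $n_{\sigma\theta}a+1$ along some component;
\item $\mathsf U\wp$ has order at most $\lceil(a_{\sigma^{-1}\theta}+1)/n_\theta\rceil$;
\item $\lambda\wp$ has order at most~$a$.
\end{itemize}
The first order is at least two, so it is visible modulo~$\omega(Z)$, and it exceeds~$a$. By~\eqref{eq:congruence},
$$n_{\sigma\theta}\,a+1\leq\left\lceil\frac{a_{\sigma^{-1}\theta}+1}{n_\theta}\right\rceil.$$
This forces $n_{\sigma\theta}=n_\theta=1$ and $a_{\sigma^{-1}\theta}=a$. We may therefore repeat the argument with~$\sigma^{-2}\theta$ in place of~$\theta$, and so on. Since~$\sigma$ is cyclic, every~$n_\theta$ equals~$1$. This contradicts~(G1).
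\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:classical}]
If $T_v-\lambda_v$ had a non-zero kernel on $H^1_Z(W,\omega\otimes A)$, the kernel would contain a non-zero element killed by~$\m_A$. By left exactness, this element would lie in $H^1_Z(W,\omega\otimes k)\otimes_kA[\m_A]$, contrary to Lemma~\ref{lemma:poles}. By~\eqref{eq:local}, an eigenvector on~$W\setminus Z$ therefore extends uniquely to~$W$. By uniqueness, the extension satisfies the same equations at the other places above~$p$. We conclude by treating these places one at a time.
\end{proof}

\section{Passage from weight~\texorpdfstring{$\kappa$}{kappa} to weight one}

Let~$A$ be a non-zero Artinian quotient of~$R$, with representation~$\rho$ and markings~$\chi_w$. Define elements $b(\fa)\in A$ by the formal Euler product
$$\sum_\fa b(\fa)[\fa]=\prod_{w\nmid\n}\det\bigl(1-\rho(\Frob_w)[w]\bigr)^{-1}\prod_{w\in P}\bigl(1-\chi_w(\Frob_w)[w]\bigr)^{-1}.$$
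The first product includes the places above~$p$.

\begin{prop}\label{prop:form}
There is a form $f\in S_1(\n,A)$, with nebentypus~$\det\rho$, such that $a(\fa,f)=b(\fa)$ for all~$\fa$.
\end{prop}

\begin{proof}
\emph{Choice of weight.} Let~$p^m$ be the characteristic of~$A$. Choose $\kappa\geq m+2$ such that $(p-1)p^{m-1}$ divides~$\kappa-1$ and~\eqref{eq:flat} holds. This is possible. Indeed, suppose that~\eqref{eq:flat} fails for odd~$\kappa$. Then~$p=2$, and applying~$\det\rho$ to a product of an odd number of complex conjugations gives $-1=1$ in~$A$. So~$m=1$, and we may take~$\kappa$ even. In~$A$ we now have $\eps^{\kappa-1}=1$ and $p^{\kappa-1}=0$, and~$\det\rho$ defines a map $\Lambda\to A$.

\smallskip
\emph{Adjoining eigenvalues at~$p$.} For~$v\mid p$, let $X^2-\lambda_vX+\delta_v$ be the characteristic polynomial of~$\rho(\Frob_v)$. Put
$$\At=\bigotimes_{v\mid p}A[\alpha_v]/(\alpha_v^2-\lambda_v\alpha_v+\delta_v).$$
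Over~$\At$, the character $\Frob_v\mapsto\alpha_v$ is a marking of~$\rho|G_v$. So each local factor of~$\At$ receives a map from the ring~$R_\kappa$ for the corresponding choice of the~$\chibar_v$. Proposition~\ref{prop:universal} gives forms $f_1,f_2\in S_\kappa(U',\At)$. Their Euler factor at~$v\mid p$ is $(1-\alpha_vX)^{-1}$.

\smallskip
\emph{Removing~$w_0$.} Over~$\At$, the characters~$\mu_1$, $\mu_2$ and~$\psi_0$ are unramified at~$w_0$. By~(F1), the forms~$f_i$ are invariant under the Iwahori subgroup at~$w_0$. Let $\beta_i=\mu_i(\Frob_{w_0})$. The difference $\beta_1-\beta_2$ is a unit, so we may put
$$\tilde g=\frac{\beta_1f_1-\beta_2f_2}{\beta_1-\beta_2},\qquad\tilde g'=\frac{f_1-f_2}{\beta_1-\beta_2}.$$
The Euler factor of~$\tilde g$ at~$w_0$ is $(1-\beta_1X)^{-1}(1-\beta_2X)^{-1}$, and that of~$\tilde g'$ is~$X$ times this. So~$\tilde g'$ is a unit multiple of $\diag(\varpi_{w_0}^{-1},1)\tilde g$, where~$\varpi_{w_0}$ is a uniformizer. It follows that~$\tilde g$ is fixed by both the upper and the lower Iwahori subgroup. These generate $\GL_2(\OL_{F,w_0})$, and so $\tilde g\in S_\kappa(\n,\At)$.

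\smallskip
\emph{Returning to~$A$.} The sequences~$\alpha_v^i$ and~$b(v^i)$ satisfy the same linear recurrence. Hence there is an $A$-linear map $\At\to A$ which sends $\prod\alpha_v^{i_v}$ to $\prod b(v^{i_v})$ for all~$i_v\geq0$. Applying it to~$\tilde g$, we obtain $g\in S_\kappa(\n,A)$ with nebentypus~$\det\rho$ and $a(\fa,g)=b(\fa)$ for all~$\fa$.

\smallskip
\emph{Lowering the weight.} Pass to a sufficiently small normal subgroup of~$U_1(\n)$, let~$h$ be as in~(F2), and put $f=g/h\in H^0(Y^{\mathrm{ord}},\omega\otimes A)$. The $q$-expansion principle applies to sections over~$Y^{\mathrm{ord}}$, since they extend to~$Y$ after multiplication by a power of~$h$. Formula~\eqref{eq:hecke} also applies, since it is a computation in the formal neighbourhoods of the cusps, which are ordinary. In weight one it gives
$$a(\fa,T_vf)=b(\fa v)+\delta_v\,b(\fa v^{-1})=\lambda_v\,b(\fa).$$
Thus $T_vf=\lambda_vf$ for all~$v\mid p$. By Theorem~\ref{theorem:classical}, $f$ extends to~$Y$. The extension is $U_1(\n)$-invariant by uniqueness, and it is cuspidal because~$hf=g$.
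\end{proof}

\subsection{Proof of Theorem~\ref{theorem:main}}
As an $\OL$-module, $A$ embeds in a finite sum of copies of~$E/\OL$, so~$\T$ acts on~$S_1(\n,A)$. By~\eqref{eq:hecke}, the form of Proposition~\ref{prop:form} is a normalized eigenform for~$\T$. Its eigenvalues define a homomorphism $\T\to A$ which carries~$\m$ into~$\m_A$. Hence~$\m$ is proper, and so maximal.

Compose this homomorphism with the surjection of Proposition~\ref{prop:surj}:
$$R\to\T_\m\to A.$$
The composite agrees with the quotient map on the traces of Frobenius elements and on the~$\chi_w(\Frob_w)$, so it is the quotient map. The kernel of $R\to\T_\m$ therefore vanishes in every Artinian quotient of~$R$, and is zero.

Finally, by~(F1), a form in $S_1(\n,E/\OL)[\m]$ is determined by its first Fourier coefficient. By Nakayama's lemma, this coefficient generates the dual of~$S_1(\n,E/\OL)_\m$ over~$\T_\m$. The dual is a faithful module, so it is free of rank one. \qed

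\end{document}
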